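# A priori estimates for differential operators in the plane, and the rational multipliers of $L^p(\mathbb R^2)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give necessary and sufficient algebraic conditions for the estimate $\|Q(D)f\|_p\le C\|P(D)f\|_p$, for arbitrary constant-coefficient systems in two variables and every $2<p\le\infty$. As a consequence we determine the rational Fourier multipliers of $L^p(\mathbb R^2)$ for every $1\le p\le\infty$, endpoints included, and the rational functions on the two-torus with absolutely convergent Fourier series. We also show that an $L^1$ estimate can hold while the corresponding $L^\infty$ estimate fails.

## 1. Introduction

Let $P$ be an $N\times n$ matrix and $Q$ a row of $n$ complex polynomials on $\mathbb R^2$. Put $D=-i\nabla$. We ask when

$$\|Q(D)f\|_p\le C\|P(D)f\|_p,\qquad f\in C_c^\infty(\mathbb R^2;\mathbb C^n).\tag{$E_p$}$$

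For $P=(P_1,\dots,P_{N-1},1)^T$ this is the subordination problem studied by de Leeuw and Mirkil [dLM] and by Limanskii and Malamud [LM1]. Weak coercivity is the case where $Q$ runs over all monomials of lower order. Testing on slowly truncated exponentials shows that $(E_p)$ implies

$$|Q(\xi)w|\le C|P(\xi)w|\qquad(\xi\in\mathbb R^2,\ w\in\mathbb C^n).\tag{1}$$

For $p=2$ the converse follows from Plancherel's theorem.

Write $\mathcal M_p$ for the multipliers of $L^p$. Here $\mathcal M_\infty=\mathcal M_1$ is the algebra of Fourier transforms of finite measures. Put $A=\mathcal FL^1$.

### Previous results

- **$p=\infty$.** De Leeuw and Mirkil [dLM] showed that $(E_\infty)$ means $Q=MP$ with $M\in\mathcal M_\infty$. They deduced a necessary condition on principal parts, which Malamud [M] extended to the anisotropic case. Boman [B] settled the case of monomials. Limanskii and Malamud [LM1] classified the weakly coercive single operators in two variables and treated certain products of elliptic operators. See also the survey [LM2].
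- **$p=1$.** The theorems of Ornstein [O], Kirchheim–Kristensen [KK] and Kazaniecki–Stolyarov–Wojciechowski [KSW] concern homogeneous or quasihomogeneous operators.
- **$1<p<\infty$.** Littman, McCarthy and Rivière [LMR] found that bounded rational functions need not be multipliers. Kenig and Tomas [KT] proved that $(\xi_2-\xi_1^2+i)^{-1}\in\mathcal M_p$ only for $p=2$, and studied second-order operators. Ruiz [R] treated other curves. Sharp positive results for model curves are in [CS, H, RS].
- **The torus.** After work of Dautov [Da] on the stability of digital filters, Tsikh [T] considered meromorphic functions on the closed bidisc. He proved that Hölder continuity of order $1/2$ implies absolute convergence of the Taylor series, and that no smaller order does.

To my knowledge, no algebraic criterion covering all operators was known for any $p\ne2$ in any dimension above one, even for $N=n=1$.

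### Arcs

Let $K$ be the algebraically closed field of convergent complex Puiseux series in $t$, with finitely many negative powers. Its elements are germs of functions of $t>0$. Limits and orders of magnitude refer to $t\to0$.

An *arc* is a pair $\gamma$ of real series on which no nonzero real affine function $\ell$ vanishes identically. The orders of the series $\ell(\gamma)$ take exactly three values. Hence there are *adapted* affine coordinates $x,y$ with
$$|x(\gamma)|\asymp t^{k_1},\qquad |y(\gamma)|\asymp t^{k_2},\qquad 0,k_1,k_2\text{ distinct}.$$

The *end* of $\gamma$ is the common zero set of the affine functions that tend to $0$ along $\gamma$. It is the limit point if $\gamma$ is bounded, the asymptote if $\gamma$ has one, and $\mathbb R^2$ otherwise.

For distinct arcs, let $\delta(\gamma,\gamma')$ be the power of $t$ such that
$$\delta(\gamma,\gamma')\asymp\min\Big\{1,\ \Big|\frac{x(\gamma')}{x(\gamma)}-1\Big|+\Big|\frac{y(\gamma')}{y(\gamma)}-1\Big|\Big\}.$$
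The arcs are *close* if $\delta\to0$. On $\gamma$ we have $|c_0+c_1x+c_2y|\asymp|c_0|+|c_1x|+|c_2y|$. So closeness means that $\ell(\gamma')/\ell(\gamma)\to1$ for every $\ell$, and $\delta$ is then the slowest rate of convergence. Thus $\delta$ is symmetric and independent of the adapted coordinates, closeness is an equivalence relation, and close arcs have the same end.

A *pencil* is a family of close arcs $\gamma_s=\gamma+st^q\mathbf e$, $s\in\mathbb R$, where $q\in\mathbb Q$ and $\mathbf e\in\mathbb R^2\setminus0$. A *solution along* $\gamma$ is a bounded row $v\in K^N$ with $vP(\gamma)=Q(\gamma)$.

### Results

**Theorem 1.** Let $2<p\le\infty$ and assume (1). Then $(E_p)$ holds if and only if the appropriate condition below holds.

**(a)** $2<p\le4$. For every pencil there is $c\in\mathbb C^N$ such that, for all but finitely many $s$, some solution along $\gamma_s$ tends to $c$.

**(b)** $4<p<\infty$. For every finite set of arcs there are solutions $v_\gamma$ along them with
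$$v_\gamma-v_{\gamma'}=O\big(\delta(\gamma,\gamma')^{1/2-2/p}\big).$$

**(c)** $p=\infty$. For every finite set of arcs there are solutions $v_\gamma$ along them with
$$v_\gamma-v_{\gamma'}=o\big(\delta(\gamma,\gamma')^{1/2}\big)\quad\text{whenever $\gamma\neq\gamma'$ have the same end.}$$

In each case $(E_p)$ is also equivalent to $Q=MP$ with $M\in\mathcal M_p^N$. It suffices to check finitely many explicit pencils in (a), and one explicit finite set of arcs in (b) and (c).

**Corollary 2.** Fix the sizes and degrees of $P,Q$, and let $p>2$ be rational or infinite. The pairs satisfying $(E_p)$ form a semialgebraic set. For algebraic coefficients, $(E_p)$ is decidable.

**Corollary 3.** Let $m$ be a bounded rational function on $\mathbb R^2$. Let $h(m)$ be the largest $\alpha\in[0,\frac12]$ such that $m(\gamma)-m(\gamma')=O(\delta(\gamma,\gamma')^\alpha)$ for all pairs of arcs. Then $h(m)$ is rational. For $1<p<\infty$, $p\ne2$,
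$$m\in\mathcal M_p\iff h(m)>0\ \text{ and }\ h(m)\ge\Big|1-\frac2p\Big|-\frac12 .$$
Moreover, $m\in\mathcal M_1$ if and only if $m(\gamma)-m(\gamma')=o(\delta(\gamma,\gamma')^{1/2})$ for all pairs with the same end.

Thus $\{p:m\in\mathcal M_p\}$ is $\{2\}$, an interval $[p_0',p_0]$ with rational $p_0>4$, the interval $(1,\infty)$, or $[1,\infty]$.

**Corollary 4.** Let $m$ be a bounded function on $\mathbb R^2/2\pi\mathbb Z^2$ that is locally a quotient of analytic functions. Its Fourier series converges absolutely if and only if $m(\gamma)-m(\gamma')=o(\delta(\gamma,\gamma')^{1/2})$ for all pairs of arcs with the same limit point.

Such arcs satisfy $|\gamma-\gamma'|=o(\delta)$, so this contains Tsikh's sufficient condition.

**Theorem 5.** Let $L=D_2-D_1^2$. The estimate
$$\|Lf\|_p\le C\big(\|(D_1+i)f\|_p+\|(D_1+i)L^2f\|_p\big)$$
holds for $p=1$ and fails for $p=\infty$.

So for systems the range $p<2$ is not dual to the range $p>2$. I do not characterize that range for systems, nor treat higher dimensions.

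**Example.** For $p\geq 2$, the estimate
$$\|D_1f\|_p\lesssim\|D_1Lf\|_p+\|(D_1+L^2)f\|_p+\|f\|_p$$
holds exactly when $p\le4$. Condition (1) is immediate. Write $L$ also for the symbol. For (a), use the solution $(1/L,0,0)$ if $L$ is generically unbounded on the pencil. Otherwise use $(0,\xi_1/(\xi_1+L^2),0)$ if $\xi_1$ is unbounded, and $(0,0,\xi_1)$ if it is bounded. For $p>4$, solutions along the four close arcs $\xi_1=1/t$, $L=\pm1,\pm1/t$ would have a common limit $c$. This would satisfy both $c_2\pm c_1=1$ and $c_2\pm c_1=0$.

## 2. Reduction to projections

Assume (1). Let $U$ be the Zariski open set where $P$ has maximal rank. On $U$ the Moore–Penrose inverse $P^+$ is rational. Put
$$\Pi=PP^+,\qquad b=QP^+ .$$
Then $\Pi$ is an orthogonal projection, $\Pi P=P$ and $b\Pi=b$. By (1), $b$ is bounded and $bP=Q$. Hence on $U$
$$vP=Q\iff v\Pi=b.\tag{2}$$
For any row $v$, the row $v+b-v\Pi$ solves (2).

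For a bounded rational function in lowest terms, each real zero of the denominator is a zero of the numerator. By Bézout's theorem there are finitely many such zeros. So $b$ and $\Pi$ have a common denominator $S$ with finitely many real zeros.

We use freely that $(E_p)$ and multiplier norms are invariant under affine changes of the frequency variable.

## 3. Necessity

### 3.1. The range $p>4$

**Lemma 6.** Let $\Gamma$ be a finite set of arcs. Let $L_i$ be finitely many affine functions over $K$ of $v=(v_\gamma)_{\gamma\in\Gamma}$, and let $\varpi_i$ be real powers of $t$. Suppose that the equations $v_\gamma P(\gamma)=Q(\gamma)$ cannot be solved over $K$ with all $L_i(v)=O(\varpi_i)$. Then, identically in $v$,
$$1=\sum_ih_iL_i(v)+\sum_\gamma\big(Q(\gamma)-v_\gamma P(\gamma)\big)k_\gamma,\tag{3}$$
where $k_\gamma\in K^n$, $h_i\in K$ and $h_i=o(1/\varpi_i)$. The same holds with $O$ and $o$ interchanged.

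*Proof.* By (1) the equations are solvable. The image of their solution set under $(L_i)$ is an affine subspace. Describe it by independent equations. Choose a maximal minor, with column set $I$, for which $|\det|\prod_{i\in I}\varpi_i$ has the largest order of magnitude. By Cramer's rule the equations become
$$w_i+\sum_{k\notin I}C_{ik}w_k=d_i\quad(i\in I),\qquad C_{ik}=O(\varpi_i/\varpi_k).$$
The point with $w_I=d$ and all other coordinates zero lies in the subspace. So some $d_i$ is not $O(\varpi_i)$, respectively not $o(\varpi_i)$. Divide that equation by $d_i$ to obtain $h$. The affine function $1-\sum h_iL_i$ vanishes on the solution set, so it is a linear combination of the original equations. ∎

Put $\langle F\rangle_\tau=\int_1^2F(\tau s)\,ds$. Take adapted coordinates for $\gamma$, write $z\cdot\xi=z_1x+z_2y+\text{const}$, and put $R=|z_1|\tau^{k_1}+|z_2|\tau^{k_2}$. For $h\in K$, an arc $\gamma'$ close to $\gamma$, and small $\tau$, we claim that uniformly in $z$
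$$\begin{aligned}|\langle he^{iz\cdot\gamma}\rangle_\tau|&\lesssim|h(\tau)|(1+R)^{-1/2},\\ |\langle h(e^{iz\cdot\gamma}-e^{iz\cdot\gamma'})\rangle_\tau|&\lesssim|h(\tau)|(1+R)^{-1/2}\min\{1,R\,\delta(\tau)\}.\end{aligned}\tag{4}$$

Let $\Phi(s)=z\cdot\gamma(\tau s)$. The derivatives of $s^{k_1}$ and $s^{k_2}$ have nonzero Wronskian. Therefore $|\Phi'|+|\Phi''|\gtrsim R$, while $\|\Phi'\|_{C^2}\lesssim R$. Van der Corput's lemma on boundedly many subintervals gives the first bound. The function $\Psi(s)=z\cdot(\gamma'-\gamma)(\tau s)$ has $C^3$ norm $O(R\delta)$. So the phases $\Phi+u\Psi$, $0\le u\le1$, satisfy the same conditions. The second bound follows from the first and from
$$e^{i(\Phi+\Psi)}-e^{i\Phi}=i\Psi\int_0^1e^{i(\Phi+u\Psi)}du.$$

For each fixed $z\ne0$ we have $|\Phi'|\gtrsim R$ for small $\tau$, because $z\cdot\gamma$ is a single Puiseux series. Thus for fixed $z$ the exponent $-1/2$ in (4) improves to $-1$.

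**Necessity of (b).** We may treat each class of close arcs separately. Apply Lemma 6 to the components of $v_\gamma$ with weight $1$, and of $v_\gamma-v_{\gamma'}$ with weight $\delta^{1/2-2/p}$. If (b) fails we obtain (3). Define
$$f_\tau(z)=\sum_\gamma\langle k_\gamma e^{iz\cdot\gamma}\rangle_\tau .$$
By (4), $f_\tau$ and its derivatives lie in $L^p$, since $p>4$. So $(E_p)$ applies to $f_\tau$ by truncation.

Taking $v=0$ in (3) gives $Q(D)f_\tau(0)=1$. By Bernstein's inequality,
$$\tau^{(k_1+k_2)/p}\|Q(D)f_\tau\|_p\gtrsim1.$$
The linear part of (3) says that $\sum v_\gamma P(\gamma)k_\gamma=\sum h_iL_i(v)$. Substitute for $v_\gamma$ a coordinate row times $e^{iz\cdot\gamma}$. This expresses each component of $P(D)f_\tau$ as a sum of the averages in (4), with $h=o(1)$ and $h=o(\delta^{2/p-1/2})$ respectively. Since
$$\int_0^\infty(1+R)^{-p/2}\min\{1,R\delta\}^pR\,dR\lesssim\delta^{p/2-2},$$
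we get $\tau^{(k_1+k_2)/p}\|P(D)f_\tau\|_p\to0$. This contradicts $(E_p)$.

**Necessity of (c).** As in [dLM], the Hahn–Banach theorem gives a row $\mu$ of finite measures with $Q(D)f(0)=\int d\mu\,P(D)f$. Testing on truncated exponentials gives $Q=MP$, where $M(\xi)=\int e^{iz\cdot\xi}d\mu(z)$.

Let $\gamma$ have end $e$. If the linear function $z\cdot\xi$ is constant on $e$, then $z\cdot\gamma$ tends to that constant, which we denote by $z\cdot e$. Otherwise $z\cdot\gamma$ is unbounded and $R\to\infty$. Let $c_e$ be the integral of $e^{iz\cdot e}d\mu$ over the $z$ of the first kind.

Now use dominated convergence, with (4) as the uniform bound and its improvement for fixed $z$. For bounded $h\in K$ and arcs $\gamma\ne\gamma'$ with end $e$, we obtain
$$\langle h(M(\gamma)-c_e)\rangle_\tau\to0,\qquad\langle h\,\delta^{-1/2}(M(\gamma)-M(\gamma'))\rangle_\tau\to0.\tag{5}$$

Apply the second form of Lemma 6 to $v_\gamma-c_e$ with weight $1$, and to the differences in (c) with weight $\delta^{1/2}$. If (c) fails, substitute $v_\gamma=M(\gamma(t))$ in (3) and average. By (5) we get $1=0$.

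Note that (5) holds for every $M\in\mathcal M_\infty$. Therefore, if $M(\gamma)$ and $M(\gamma')$ are Puiseux series and the arcs have the same end, then
$$M(\gamma)-M(\gamma')=o(\delta^{1/2}).\tag{6}$$

### 3.2. The range $2<p\le4$

We adapt the arguments of Fefferman [F] and Kenig–Tomas [KT]. Given a pencil, choose coordinates with $\mathbf e=(0,1)$ in which $x(\gamma)$ tends to $0^+$ or $+\infty$. The pencil consists of graphs $y=a(x)+s\,r(x)$. Let $a^*$ be $a$ with its constant and linear terms removed. Closeness gives $r=o(a^*)$, and $|a^*|\asymp x^2|a''|$.

Outside a finite set $Z$ of values of $s$, the graphs eventually lie in $U$, and $b,\Pi$ tend along them to rational functions $b_0(s),\Pi_0(s)$. Both statements hold locally uniformly in $s$. If $b_0=c\Pi_0$ for a constant $c$, the solutions $c+b-c\Pi$ give (a).

Suppose there is no such $c$. Then the functional $\int b_0w$ is not a linear combination of the components of $\int\Pi_0w$. So there is a column $w\in C_c^\infty(\mathbb R\setminus Z)$ such that the inverse Fourier transforms $q$ of $b_0w$ and $g$ of $\Pi_0w$ satisfy
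$$q(0)=1,\qquad g(0)=0.$$

Fix $\epsilon\neq0$ with the sign of $a''/r$, and change variables by
$$x=X+\sigma\eta_1,\qquad y=a(X)+a'(X)\sigma\eta_1+r(X)\eta_2,\qquad\sigma^2=2\epsilon r(X)/a''(X).$$
As $X$ tends to $0$ or $\infty$, we have $\sigma=o(X)$. Hence $(y-a(x))/r(x)\to\eta_2-\epsilon\eta_1^2$ in $C^\infty_{\rm loc}$, and $b,\Pi$ converge smoothly where this limit avoids $Z$. Apply $(E_p)$ to $\hat f=P^+w(\eta_2-\epsilon\eta_1^2)\hat\phi$, where $\hat\phi\in C_c^\infty$, and pass to the limit:
$$\|(b_0w)(D_2-\epsilon D_1^2)\phi\|_p\le C\|(\Pi_0w)(D_2-\epsilon D_1^2)\phi\|_p .$$

Take $\phi=\sum_i\pm e^{iz\cdot\zeta_i}\phi_i$, with $\zeta_i=(\theta_i/2\epsilon,\theta_i^2/4\epsilon)$ and $\hat\phi_i=\hat\varphi_i(\eta_1)\tilde w(\eta_2-\theta_i\eta_1)$. Here $\hat\varphi_i,\tilde w\in C_c^\infty(\mathbb R)$ and $\tilde w=1$ on the support of $w$. Apply Khintchine's inequality and let $\epsilon\to0$. We obtain
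$$\int|q(s)|^p\mathcal N(s)\,ds\le C'\int|g(s)|^p\mathcal N(s)\,ds,\qquad \mathcal N(s)=\int\Big(\sum_i|\varphi_i(z_1+\theta_is)|^2\Big)^{p/2}dz_1.\tag{7}$$
By density this holds for all finite families $\varphi_i\in L^p(\mathbb R)$, $\theta_i\in\mathbb R$. Rescaling the slopes, we may replace $q(s),g(s)$ by $q(\lambda s),g(\lambda s)$. Fix $\lambda>0$ so small that $|q(\lambda s)|^p-C'|g(\lambda s)|^p\ge\frac12$ for $|s|\le2$. Then (7) gives
$$\int_{-2}^2\mathcal N\lesssim\sup_{|s|\ge2}\mathcal N(s).\tag{8}$$

We contradict (8) with a variant of the Kakeya construction in [Ke]. Take the indicator functions of the $2^k$ strips
$$0\le z_1-\sum_{i=1}^k\omega_i2^{-i}e^{-i/k}(s-i/k)\le2^{-k},\qquad\omega\in\{0,1\}^k.$$
For $|s|\ge2$, the coefficient of each $\omega_i$ is at most half the preceding one in modulus. The sums are therefore $e^{-1}2^{-k}$-separated, and $\mathcal N(s)\lesssim1$.

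For $0\le s\le\frac12$, put $j=\lfloor ks\rfloor$. The terms with $i>j$ contribute $O(2^{-j}/k)$, and the other terms give at most $2^j$ values. So the cross-sections have total length $1$, while their union has length $O(1/k)$. Hölder's inequality gives $\mathcal N(s)\gtrsim k^{p/2-1}$. This contradicts (8) for large $k$.

## 4. Multipliers near a curve

Let $x=t$ or $x=1/t$. Fix a real series $a^*\sim cx^\nu$ with $c\neq0$ and $\nu\ne0,1$. Let $X_j$ be the value of $x$ at $t=2^{-j}$, for large $j$. Divide $x$ by $X_j$ and $y$ by $|a^*(X_j)|$. The graph of $a^*$ becomes a graph $y=a(x)$, with $|a'|\asymp|a''|\asymp1$ and bounded derivatives on $[\frac14,4]$, uniformly in $j$.

A *bump of level $j$, thickness $\delta\le1$ and size $\sigma$* is a function which in these coordinates equals
$$\sigma F\big(x,(y-a(x))/\delta\big),$$
with $F$ in a fixed bounded subset of $C_c^\infty([\frac12,2]\times\mathbb R)$.

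**Lemma 7.** Let $4<p<\infty$ and $\alpha=\frac12-\frac2p$.

1. A bump $m$ satisfies $\|m\|_A\lesssim\sigma\delta^{-1/2}$ and $\|m\|_{\mathcal M_p}\lesssim\sigma\delta^{-\alpha}$.
2. Let $m_j$ be bumps of distinct levels $j$, thicknesses $\delta_j$ and sizes $\delta_j^\alpha$. Then $\|\sum m_j\|_{\mathcal M_p}\lesssim1+\sum\delta_j^\epsilon$, for some $\epsilon=\epsilon(p)>0$.
3. Let $m_{j,l}$, $0\le l\le Cj$, be bumps of level $j$, thickness $2^{-l}$ and size $1$. Then $\sum_jj^{-1}\sum_lm_{j,l}\in\mathcal M_4$.

*Proof.* It suffices to bound finite sums uniformly. Let $f_j$ be a smooth Littlewood–Paley piece of $f$ in the first variable, with $\hat f_j=\hat f$ for $X_j/2\le x\le2X_j$. For $2\le p<\infty$ we have $\sum\|f_j\|_p^p\lesssim\|f\|_p^p$.

**Part 1.** Let $\sigma=1$. Cut $m$ smoothly into $O(\delta^{-1/2})$ pieces over $x$-intervals of length $\delta^{1/2}$. An affine map turns each piece into a function with bounded support and bounded $C^2$ norm. So each piece has bounded $A$ norm.

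Choose a real $\beta\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$, and put $U_s=\beta(D_1)e^{isa(D_1)}$. Fourier inversion of $F$ writes $m(D)$ as a superposition of the $U_s$ composed with translations. Minkowski's and Hölder's inequalities give, also for $p=4$,
$$\|m(D)f\|_p^p\lesssim\int\delta(1+\delta|s|)^{-p}\|U_sf\|_p^p\,ds.\tag{9}$$
We use the following theorem of Rogers and Seeger [RS, Proposition 3.1, $d=1$]:
$$\int_{-\lambda}^\lambda\|U_sg\|_{L^p(\mathbb R)}^p\,ds\lesssim\lambda^{p/2-1}\|g\|_{L^p(\mathbb R)}^p\qquad(p>4,\ \lambda\ge1).$$
Their proof is uniform over phases with bounded derivatives and $|a''|\gtrsim1$. Inserting this in (9) proves part 1.

**Part 2.** We use the sharp function, as in [RS]. Put $g_j=m_j(D)f=m_j(D)f_j$. Let $I$ be a horizontal segment of length $2^l/X_j$, $l\ge0$, and put $k=\min\{2^l,\delta_j^{-1/2}\}$.

Group the pieces from part 1 into $O(k)$ blocks over intervals of length $O(X_j/k)$. Each block has $A$ norm $O(\delta_j^{\alpha-1/2}/k)$. Multiply the corresponding parts of $g_j$ by a Schwartz function adapted to $I$, at least $1$ on $I$, with spectrum of length $O(1/|I|)$. Their spectra along the line still have bounded overlap. Plancherel's theorem and Cauchy–Schwarz give
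$$\frac1{|I|}\int_I|g_j|\lesssim k^{-1/2}\delta_j^{\alpha-1/2}\|f\|_\infty.\tag{10}$$

Let $O_{j,l}(z)$ be the mean oscillation of $g_j$ on the horizontal dyadic segment of length $2^l/X_j$ containing $z$. For $4<q<p$, part 1 and the maximal theorem bound $\sup_lO_{j,l}$ in $L^q$ by $C\delta_j^{\alpha-1/2+2/q}\|f\|_q$. Interpolate this with (10). The powers of $\delta_j$ cancel, and for some $\epsilon>0$
$$\Big\|\sup_{l'\ge l}O_{j,l'}\Big\|_p\lesssim\min\{2^l,\delta_j^{-1/2}\}^{-2\epsilon}\|f_j\|_p\qquad(l\ge0).$$
For $l<0$, Poincaré's and Bernstein's inequalities give $\|O_{j,l}\|_p\lesssim2^l\|f_j\|_p$.

On a given segment, distinct $j$ correspond to distinct $l$. So the horizontal dyadic sharp function of $\sum g_j$ is at most
$$\sum_l\ \sup_{j:\,2^l\le\delta_j^{-1/2}}O_{j,l}\ +\ \sum_j\ \sup_{l:\,2^l>\delta_j^{-1/2}}O_{j,l}.$$
Bound the supremum in $j$ by the $\ell^p$ norm, and apply the Fefferman–Stein inequality on each horizontal line.

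**Part 3.** We first prove the following relative of the logarithmic $L^4$ estimate in [H]:
$$\int_{-\lambda}^\lambda\|U_sg\|_{L^4(\mathbb R)}^4\frac{ds}{1+|s|}\lesssim\log\lambda\,\|g\|_4^4\qquad(\lambda\ge2).\tag{11}$$
Put $G_h(x)=\hat g(x+h)\overline{\hat g(x)}$. By Plancherel's theorem, for every $w$,
$$\int|\check G_h(w)|^2dh=c\int|g(z+w)|^2|g(z)|^2dz\lesssim\|g\|_4^4 .$$
The Fourier transform of $|U_sg|^2$ at $h$ is a constant multiple of $B(h,sh)$, where
$$B(h,\sigma)=\int e^{i\sigma v_h(x)}\beta(x+h)\beta(x)G_h(x)\,dx,\qquad v_h(x)=\frac{a(x+h)-a(x)}h .$$
On the support of the integrand, $|h|\le4$ and $|v_h'|\asymp1$.

Let $\phi$ be supported in $[-T,T]$, $T\ge1$. The function $\Theta=\beta(x+h)\beta(x)\check\phi(v_h(x))$ satisfies $\|\Theta\|_2+T^{-1}\|\Theta'\|_2\lesssim\|\phi\|_2$. By duality,
$$\int_{-T}^T|B(h,\sigma)|^2d\sigma\lesssim\int|\check G_h(w)|^2(1+|w|/T)^{-2}dw.$$
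The integral of the right side in $h$ is $O(T\|g\|_4^4)$. Taking $\Theta=\beta(x+h)\beta(x)e^{i\sigma v_h}$ shows likewise that $\int\sup_{|\sigma|\le1}|B|^2dh\lesssim\|g\|_4^4$.

Now $\|U_sg\|_4^4=c\int|B(h,sh)|^2dh$. The region $|sh|\le1$ contributes $O(\log\lambda\,\|g\|_4^4)$ to (11). Since $ds/|s|=d\sigma/|\sigma|$, each of the $O(\log\lambda)$ dyadic regions $|sh|\asymp T\ge1$ contributes $O(\|g\|_4^4)$. This proves (11).

Summing (9) over $l$ and using (11) gives $\sum_l\|m_{j,l}(D)f\|_4^4\lesssim j\|f_j\|_4^4$. Hence
$$F_j=j^{-1}\sum_l|m_{j,l}(D)f|^2\quad\text{satisfies}\quad\|F_j\|_2\lesssim\|f_j\|_4^2.$$
By Littlewood–Paley theory and Cauchy–Schwarz, it remains to show that $\|\sum F_j\|_2\lesssim\|f\|_4^2$. We use almost orthogonality in the spirit of [ASV].

In the coordinates of level $j$, the spectrum of $|m_{j,l}(D)f|^2$ lies within $O(2^{-l})$ of a sector $|y|\asymp|x|$. Remove smoothly the frequencies below $C2^{-l}$, with $C$ large. What remains has spectrum in a slightly larger sector of this kind. The removed part is bounded by a constant times
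$$\Phi_l*|m_{j,l}(D)f_j|^2\lesssim\Phi_l*|f_j|^2,\qquad\Phi_l(z)=2^{-2l}(1+2^{-l}|z|)^{-4}.$$
The inequality holds because $m_{j,l}(2^{-l}\,\cdot)$ has bounded $C^2$ norm, and so multiplies $H^{-2}$ boundedly.

Thus, in the original coordinates, $F_j=H_j+O(A_j|f_j|^2)$. Here $A_j$ is a symmetric positive averaging operator dominated by the strong maximal function. The function $H_j$ has spectrum in $|y|\asymp X_j^{\nu-1}|x|$, and $\|H_j\|_2\lesssim\|f_j\|_4^2$. These sectors have bounded overlap, so $\|\sum H_j\|_2\lesssim\|f\|_4^2$. By duality and the strong maximal theorem,
$$\Big\|\sum A_j|f_j|^2\Big\|_2\lesssim\Big\|\sum|f_j|^2\Big\|_2\lesssim\|f\|_4^2.\qquad∎$$

## 5. Local solutions

We decompose the plane according to the Puiseux roots of $S$, a method familiar from [PS]. Let $\mathcal L$ be the set of real linear factors of the top-degree form of $S$, one for each direction. Replace $S$ by $S\prod_{\ell\in\mathcal L}(1+\ell^2)$. This changes neither $\mathcal L$ nor the real zeros.

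### Charts

The *base points* are $\infty$ and the real zeros of $S$. Translate a finite base point to the origin. At each base point use the four charts $(x,y)=(\pm\xi_1,\xi_2),(\pm\xi_2,\xi_1)$, with $x>0$. Put $t=x$ at a finite base point and $t=1/x$ at infinity.

Fix even smooth functions $\chi,\omega$ supported in $[-2,2]$, with $\chi=1$ on $[-1,1]$ and $\omega(s)+\omega(1/s)=1$. For small $t_0$ put
$$\kappa=\omega(y/x)\chi(t/t_0),$$
extended by zero to $x\le0$. The four functions $\kappa$ sum to $1$ in a punctured neighbourhood of the base point. For the rest of this section we fix one chart.

### The tree

A *disc* $\Delta$ is a set of real series $\{y:y-a=O(r)\}$, with centre $a$ and radius $r=r_\Delta=t^q$, $q\in\mathbb Q$. Two discs are nested or disjoint. Their *join* is the smallest disc containing both.

Call $\Delta$ *flat* if it contains an affine function of $x$. We then take its centre $a_\Delta$ to be affine and put $\delta_\Delta=1$.

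Otherwise $\Delta$ is *curved*. Let $a^*$ be its centre $a_\Delta$ with the constant and linear terms in $x$ removed. Then $r_\Delta=o(a^*)$, and we put $\delta_\Delta=r_\Delta/|a^*|$. The smallest flat disc containing $\Delta$ has radius $\asymp|a^*|$. The graphs of the elements of $\Delta$ are close arcs, with mutual distances $O(\delta_\Delta)$.

No root $\zeta\in K$ of $S(x,\cdot)$ is real. For nonreal $\zeta$, let $\Delta_\zeta$ be the disc with centre $\operatorname{Re}\zeta$ and radius $\asymp|\operatorname{Im}\zeta|$.

Start with $\Delta_0=\{y=O(x)\}$ and the discs $\Delta_\zeta$ of all roots $\zeta=O(x)$. Add their joins. Then add the smallest flat disc containing each curved member. The result is a finite tree $\mathcal T$, closed under joins, with top $\Delta_0$. Write $\Delta^+$ for the parent of $\Delta$, with the convention $\Delta_0^+=\Delta_0$. Write $\Delta'$ for a child of $\Delta$.

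A rational function $f\in K(y)$ is *admissible* if its poles $\zeta$ are nonreal and $\Delta_\zeta\in\mathcal T$ whenever $\zeta=O(x)$. Let $\|f\|_\Delta$ be the order of magnitude of $f(a+sr)$ for all but finitely many real $s$. For a polynomial $\sum f_i(y-a)^i$ this is $\sum|f_i|r^i$, and it does not depend on the centre. The entries of $b$ and $\Pi$ are admissible, and $\|b\|_\Delta,\|\Pi\|_\Delta\lesssim1$.

### A partition of unity

Fix a small $\eta>0$, and put
$$\psi_{\Delta_0}=1,\qquad\psi_\Delta=\chi\Big(\frac{y-a_\Delta}{\eta r_{\Delta^+}}\Big)\ \ (\Delta\ne\Delta_0),\qquad\theta_\Delta=\psi_\Delta-\sum_{\Delta'}\psi_{\Delta'}.$$
Centres of distinct children of $\Delta$ are $\asymp r_\Delta$ apart. So for small $t$ the functions $\psi_{\Delta'}$ have disjoint supports, on which $\psi_\Delta=1$. Clearly $\sum\theta_\Delta=1$.

Given $\Delta$, use the coordinates $x$ and $u=y-a_\Delta(x)$, and put $\rho=r_\Delta+|u|$. A function $g$ is a *$\Delta$-symbol of size $\sigma$* if
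$$|(x\partial_x)^i\partial_u^kg|\le C_{ik}\,\sigma\rho^{-k}\qquad\text{for all }i,k.$$
We work where $t$ is small and $\rho\lesssim r_{\Delta^+}$. There $\kappa$, $\psi_\Delta$ and the $\psi_{\Delta'}$ are $\Delta$-symbols of size $1$, since $|t\,h'|\lesssim|h|$ for every $h\in K$.

**Lemma 8.** Let $f$ be admissible and $\eta$ small enough. On the support of $\theta_\Delta$, $f$ is a $\Delta$-symbol of size
$$\min\Big\{\|f\|_\Delta+\frac\rho{r_{\Delta^+}}\|f\|_{\Delta^+},\ \ \frac{r_\Delta}\rho\|f\|_\Delta+\|f\|_{\Delta^+}\Big\}.$$

*Proof.* Write $f=\sum f_iu^i/\prod(y-\zeta)$.

Suppose $\Delta_\zeta\subset\Delta$. Then $|\zeta-a_\Delta|\lesssim r_\Delta$. Either $|\operatorname{Im}\zeta|\asymp r_\Delta$, or $\zeta$ is within $o(r_\Delta)$ of the centre of a child. In both cases $|y-\zeta|\gtrsim r_\Delta$ on the support of $\theta_\Delta$, and hence $|y-\zeta|\asymp\rho$.

Every other pole satisfies $|\zeta-a_\Delta|\gtrsim r_{\Delta^+}$. Indeed, either $\zeta\ne O(x)$, or the join of $\Delta$ and $\Delta_\zeta$ contains $\Delta^+$. For small $\eta$ it follows that $|y-\zeta|\asymp|\zeta-a_\Delta|$.

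By the Leibniz rule, $f$ is therefore a symbol of size $\sum_ic_i(t)\rho^{i-k}$. Here $c_i\ge0$, and $k$ counts the poles of the first kind. This sum is $\asymp\|f\|_\Delta$ at $\rho=r_\Delta$ and $\asymp\|f\|_{\Delta^+}$ at $\rho=r_{\Delta^+}$. Compare the negative powers with their values at $r_\Delta$, the positive powers with their values at $r_{\Delta^+}$, and the constant term with either. ∎

When $\Delta^+$ is curved we also need a slowly varying cutoff. Let $J$ be the middle third of the interval between the exponents of $r_{\Delta^+}$ and $r_\Delta$. Put
$$\Psi_\Delta=\frac1{|J|}\int_J\chi(u/t^q)\,dq.$$
This is a $\Delta$-symbol of size $1$.

**Lemma 9.** Put $\sigma_\alpha=\delta_\Delta^\alpha+\delta_{\Delta^+}^\alpha\,\rho/r_{\Delta^+}$. Let $g$ be a $\Delta$-symbol supported where $t\le2t_0$ and $\rho\lesssim r_{\Delta^+}$.

1. If $g$ has size $t^\epsilon\sigma_{1/2}$ with $\epsilon>0$, then $g\in A$.
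2. If $g$ has size $\sigma_\alpha$, where $\alpha=\frac12-\frac2p$ and $4<p<\infty$, then $g\in\mathcal M_p$.
3. If $\Delta^+$ is curved, then $\kappa\Psi_\Delta\in\mathcal M_4$.

*Proof.* Remove the affine part of $a_\Delta$ by an affine change of variables. Decompose $g$ dyadically in $t$ and $\rho$. There are $O(j)$ pieces with $t\asymp2^{-j}$.

If $\Delta$ is flat, the $A$ norm of each piece is at most a constant times its size, which proves part 1. Part 2 follows from the Marcinkiewicz multiplier theorem.

Let $\Delta$ be curved. By the construction of $\mathcal T$, $\delta_{\Delta^+}\asymp r_{\Delta^+}/|a^*|$. The pieces are bumps of thickness
$$\delta\asymp\rho/|a^*|\asymp\delta_\Delta\,\rho/r_\Delta\asymp\delta_{\Delta^+}\,\rho/r_{\Delta^+}.$$
In particular $\sigma_{1/2}\lesssim\delta^{1/2}$. Part 1 follows from Lemma 7(1), since $\sum j2^{-\epsilon j}<\infty$.

For part 2, split each bump in two according to the two terms of $\sigma_\alpha$. Group the first parts by $\rho\asymp2^kr_\Delta$. Their sizes are $\asymp2^{-k\alpha}\delta^\alpha$. For fixed $k$ the thicknesses are bounded and decrease geometrically in $j$. Lemma 7(2) gives the summable bound $O(2^{-k\alpha})$.

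Group the second parts by $\rho\asymp2^{-k}r_{\Delta^+}$. Their sizes are $\asymp2^{-k(1-\alpha)}\delta^\alpha$. If $\Delta^+$ is curved, Lemma 7(2) applies in the same way.

If $\Delta^+$ is flat, both size and thickness are $\asymp2^{-k}$. In normalized coordinates such a bump $m$ has bounded support and bounded gradient, and $\iint|\partial_x\partial_ym|\lesssim1$. The integral form of the Marcinkiewicz theorem [S, Ch. IV, §6] bounds the sum over $j$ in each $\mathcal M_q$, $1<q<\infty$, uniformly in $k$. The $\mathcal M_2$ norm of this sum is $O(2^{-k})$. Interpolation gives a summable bound in $\mathcal M_p$.

For part 3, localize to $t\asymp2^{-j}$ and divide $J$ into $j$ equal intervals. Each interval contributes $j^{-1}$ times a bump of size $1$ and thickness $2^{-l}$, with $0\le l\le Cj$. Each $l$ occurs boundedly often. Apply Lemma 7(3). ∎

**Proposition 10.** Let $b'$ be an admissible row with $b'\Pi=b'$. Given rows $v_\Delta\in K^N$, $\Delta\in\mathcal T$, put
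$$\varepsilon_\Delta=\|b'-v_\Delta\Pi\|_\Delta+\sum_{\Delta'}|v_{\Delta'}-v_\Delta|.$$
For small $t_0$, the equation $W\Pi=\kappa b'$ has a solution in each of the following cases.

**(a)** In $\mathcal M_4^N$, if $b'=b$, the $v_\Delta$ are constant and vanish for flat $\Delta$, and $\|b-v_\Delta\Pi\|_\Delta=o(1)$ for curved $\Delta$.

**(b)** In $\mathcal M_p^N$, $4<p<\infty$, if $v_{\Delta_0}=0$ and all $\varepsilon_\Delta=O(\delta_\Delta^{1/2-2/p})$.

**(c)** In $A^N$, if $v_{\Delta_0}=o(1)$ and all $\varepsilon_\Delta=o(\delta_\Delta^{1/2})$.

*Proof.* The row $W=\kappa\sum\theta_\Delta(v_\Delta+b'-v_\Delta\Pi)$ solves the equation. Summation by parts on the tree gives
$$W=\kappa v_{\Delta_0}+\sum_\Delta\kappa\Big[\theta_\Delta(b'-v_\Delta\Pi)+\sum_{\Delta'}(v_{\Delta'}-v_\Delta)\psi_{\Delta'}\Big].$$
We have $\|b'-v_\Delta\Pi\|_{\Delta^+}\lesssim\varepsilon_{\Delta^+}$. By Lemma 8, the term indexed by $\Delta$ is a $\Delta$-symbol of size $\varepsilon_\Delta+\varepsilon_{\Delta^+}\rho/r_{\Delta^+}$. Lemma 9 now gives (b). It also gives (c), because a Puiseux series that is $o(1)$ is $O(t^\epsilon)$ for some $\epsilon>0$.

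For (a), whenever $\Delta^+$ is curved, replace $v_\Delta$ in the definition of $W$ by
$$\tilde v_\Delta=\Psi_\Delta v_\Delta+(1-\Psi_\Delta)v_{\Delta^+}.$$
Otherwise put $\tilde v_\Delta=v_\Delta$. The equation still holds. Since $\theta_\Delta(1-\Psi_\Delta)=\psi_\Delta-\Psi_\Delta$,
$$\sum\theta_\Delta\tilde v_\Delta=\sum_{\Delta^+\text{ flat}}(v_\Delta-v_{\Delta^+})\psi_\Delta+\sum_{\Delta^+\text{ curved}}(v_\Delta-v_{\Delta^+})\Psi_\Delta.$$
After multiplication by $\kappa$, these terms lie in $\mathcal M_4$. For the first sum apply Lemma 9(2) to the flat disc $\Delta^+$. For the second apply Lemma 9(3).

It remains to treat $\kappa\theta_\Delta(b-\tilde v_\Delta\Pi)$. By Lemma 8 its size is $O(1)$ if $\Delta$ is flat, and $O(t^\epsilon+\rho/r_{\Delta^+})$ if $\Delta$ is curved and $\Delta^+$ is flat.

If $\Delta^+$ is curved, its size is $O(t^\epsilon)$. To see this, apply the first bound of Lemma 8 to $b-v_\Delta\Pi$ on the support of $\Psi_\Delta$, where $\rho/r_{\Delta^+}\lesssim t^\epsilon$. Apply the second bound to $b-v_{\Delta^+}\Pi$ on the support of $1-\Psi_\Delta$, where $r_\Delta/\rho\lesssim t^\epsilon$.

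In every case the size is $O(\sigma_\alpha)$ for small $\alpha>0$. So the term lies in $\mathcal M_p\subset\mathcal M_4$ for some $p>4$. ∎

## 6. Sufficiency in Theorem 1

It suffices to find, for each base point, a row $G\in\mathcal M_p^N$ such that Proposition 10 applies to $b'=b-G\Pi$ in all four charts. Then $G$ plus the four rows $W$ solves $M\Pi=b$ near that base point. Away from the base points, $b$ itself is a smooth solution. Patch these solutions by a finite smooth partition of unity whose members are constant near infinity. By (2) we obtain $Q=MP$ almost everywhere, with $M\in\mathcal M_p^N$. This implies $(E_p)$.

**The case $2<p\le4$.** Take $G=0$. For each curved $\Delta\in\mathcal T$, apply condition (a) to the pencil $y=a_\Delta+sr_\Delta$, and let $v_\Delta$ be the resulting constant. All but finitely many arcs of the pencil lie in $U$. By (2), $\|b-v_\Delta\Pi\|_\Delta=o(1)$. So Proposition 10(a) applies.

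**Test arcs.** In a chart at infinity, a *strip* is a disc $\{y=\sigma x+O(1)\}$ with $\sigma\in\mathbb R$. For each $\Delta\in\mathcal T$ that is not a strip, consider the graphs
$$y=a_\Delta+sr_\Delta,\qquad s\ne0.$$
For $\Delta_0$, use the centre $xt^{1/2}$ here. These graphs are arcs with a common end. Choose $\deg S+1$ of them that lie in $U$, and call them the *test arcs* of $\Delta$. Single out one of them, $\gamma_\Delta$.

Suppose solutions $v_\gamma$ are given along the test arcs. The polynomial $S(b-v_{\gamma_\Delta}\Pi)$ has degree at most $\deg S$ in $y$, since $b$ and $\Pi$ are bounded. Also $|S(\gamma)|\lesssim\|S\|_\Delta$ on each test arc of $\Delta$. Lagrange interpolation in $s$, together with (2), gives
$$\|b-v_{\gamma_\Delta}\Pi\|_\Delta\lesssim\max_\gamma|v_\gamma-v_{\gamma_\Delta}|,\tag{12}$$
where the maximum is over the test arcs of $\Delta$.

**The case $4<p<\infty$.** Take $G=0$, and apply condition (b) to the test arcs of all curved discs. Put $v_\Delta=v_{\gamma_\Delta}$ for curved $\Delta$ and $v_\Delta=0$ for flat $\Delta$.

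For flat $\Delta$ we have $\varepsilon_\Delta=O(1)$. For curved $\Delta$, the test arcs of $\Delta$ and of its children have mutual distances $O(\delta_\Delta)$. By (12), $\varepsilon_\Delta=O(\delta_\Delta^{1/2-2/p})$. So Proposition 10(b) applies.

**The case $p=\infty$.** At a finite base point, all test arcs end at that point. At infinity their end is $\mathbb R^2$, unless the disc lies strictly inside a strip. In that case the end is a line parallel to the strip.

A strip containing a member of $\mathcal T$ contains some $\Delta_\zeta$, so $S$ has a root $\sigma x+O(1)$. Hence the strip is $\{\ell=O(1)\}$ for some $\ell\in\mathcal L$. Thus the test arcs have finitely many ends that are lines, each of the form $\{\ell=u_0\}$ with $\ell\in\mathcal L$.

For $\ell\in\mathcal L$ take linear coordinates $(x',u)$ with $u=\ell$. For all but finitely many $u$, the functions $b,\Pi$ have limits $b_\ell(u),\Pi_\ell(u)$ as $x'\to\pm\infty$. These limits are ratios of top coefficients in $x'$. They are therefore the same for both signs, rational and bounded. They extend continuously to $\mathbb R\cup\{\infty\}$ and satisfy $\Pi_\ell^2=\Pi_\ell$ and $b_\ell\Pi_\ell=b_\ell$.

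Add to the test arcs the arcs
$$(x',u)=(1/t,\ t^{-\epsilon})\qquad\text{and}\qquad(x',u)=(1/t,\ u_0+t^\epsilon),$$
for every $\ell\in\mathcal L$ and every end $\{\ell=u_0\}$ found above. Their ends are $\mathbb R^2$ and $\{\ell=u_0\}$ respectively. On them, each nonzero polynomial in $u$ of bounded degree has modulus between constant multiples of $t^{C\epsilon}$ and $t^{-C\epsilon}$. Hence $b-b_\ell$ and $\Pi-\Pi_\ell$ are $O(t^{1-C'\epsilon})$ there. Choose a small rational $\epsilon>0$ so that these differences tend to zero and the arcs lie in $U$.

Apply condition (c) to this finite set. The solutions along arcs with end $e$ have a common limit $c_e$. Write $c_\infty$ for $c_{\mathbb R^2}$. The added arcs show that
$$b_\ell(\infty)=c_\infty\Pi_\ell(\infty),\qquad b_\ell(u_0)=c_e\Pi_\ell(u_0)\quad\text{for }e=\{\ell=u_0\}.\tag{13}$$

At a finite base point $e$, take $G=c_e$. At infinity, choose bounded rational rows $h_\ell(u)$ with $h_\ell(\infty)=c_\infty$ and $h_\ell(u_0)=c_e$ at these finitely many ends. Put
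$$g_\ell=h_\ell+b_\ell-h_\ell\Pi_\ell-c_\infty,\qquad G(\xi)=c_\infty+\sum_{\ell\in\mathcal L}g_\ell(\ell(\xi)).$$
By (13), $g_\ell$ vanishes at infinity. It is rational with no real poles, so it lies in $H^1(\mathbb R)\subset A(\mathbb R)$. Hence $G\in\mathcal M_\infty^N$. The discs of its poles are the strips $\{\ell=O(1)\}$. These belong to $\mathcal T$ because $1+\ell^2$ divides $S$. So $G$ is admissible.

By (13), $G(\gamma)\to c_e$ along every test arc with end $e$. Also $(c_\infty+g_\ell)\Pi_\ell=b_\ell$. Therefore $b'=b-G\Pi$ satisfies $\|b'\|_\Delta=o(1)$ on every strip $\Delta\in\mathcal T$.

Put $v_\Delta=0$ for strips and $v_\Delta=v_{\gamma_\Delta}-G(\gamma_\Delta)$ for all other discs. Then every $v_\Delta$ tends to zero. If $\Delta$ is not a strip,
$$b'-v_\Delta\Pi=(b-v_{\gamma_\Delta}\Pi)-(G-G(\gamma_\Delta))\Pi.$$
By (12), and by (6) applied to $G$, we get $\|b'-v_\Delta\Pi\|_\Delta=o(\delta_\Delta^{1/2})$.

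Finally, $v_{\Delta'}-v_\Delta=o(\delta_\Delta^{1/2})$. For flat $\Delta$ this holds because both terms tend to zero. For curved $\Delta$ it follows from condition (c) and (6). So Proposition 10(c) applies, and Theorem 1 is proved. ∎

## 7. Proofs of the corollaries

**Corollary 2.** The degree of $S$ is effectively bounded in terms of the sizes and degrees of $P,Q$. The centres used in Section 6 can be taken to be real parts of roots of $S$, affine functions, or $xt^{1/2}$. The exponents of the radii, and the number $\epsilon$, can be taken among rationals of bounded height. So the number and the semialgebraic complexity of the arcs and pencils used there are effectively bounded.

It follows that $(E_p)$ is equivalent to (1) together with the condition of Theorem 1 for all families within these bounds. By semialgebraic choice, the existence of the required Puiseux solutions is equivalent to the solvability of the corresponding equations and inequalities for all small $t$. The resulting statement is first order over $\mathbb R$. Apply the Tarski–Seidenberg theorem. ∎

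**Corollary 3.** Write $m=Q/P$ in lowest terms. Then $\Pi=1$, $b=m$, and the only solution along $\gamma$ is $m(\gamma)$. By duality we may assume $p>2$. Theorem 1 settles $4<p\le\infty$. It also shows that $h(m)$ is determined by finitely many arcs, so $h(m)$ is rational.

Let $2<p\le4$. If $h(m)>0$, then $m\in\mathcal M_q\subset\mathcal M_p$ for some $q>4$.

Conversely, let $m\in\mathcal M_p$, and take the constants $v_\Delta$ from Section 6. If $\Delta^+$ is curved, Lemma 8 shows that both $m-v_\Delta$ and $m-v_{\Delta^+}$ tend to zero at $u=(r_\Delta r_{\Delta^+})^{1/2}$. So $v_\Delta=v_{\Delta^+}$. Hence $\varepsilon_\Delta=o(1)$ for all curved $\Delta$, and Proposition 10(b) applies for some $q>4$. Thus $m\in\mathcal M_q$, and $h(m)>0$. ∎

**Corollary 4.** Absolute convergence is equivalent to $m$ belonging locally to $A$. Necessity is then (6).

For sufficiency, write $m$ near a point as a quotient of coprime analytic germs. Since $m$ is bounded, the denominator has at most an isolated real zero. In each chart, Weierstrass preparation and division give $m=H+F/S$. Here $H$ is analytic, and $F,S$ are polynomials in $y$ with coefficients analytic in $x$.

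The function $H$ satisfies the arc condition, hence so does $F/S$. The argument of Section 6 at a finite base point uses only rationality in $y$ over $K$. With $\Pi=1$ and $b=F/S$ it gives $\kappa(F/S-c)\in A$, where $c$ is the limit of $F/S$ along arcs. Also $\kappa(H-H(0))$ is a $\Delta_0$-symbol of size $t$, so it lies in $A$. The number $c+H(0)$ is the common limit of $m$ along all arcs, so it is the same in the four charts. Adding the four charts completes the proof. ∎

## 8. Proof of Theorem 5

The arcs $(t^{-1},t^{-2}\pm1)$ have $\delta=t^2$. Solutions along them satisfy $v_1+v_2=\pm(t^{-1}+i)^{-1}$. The difference of these values is not $o(t)$, so the estimate fails for $p=\infty$.

For $p=1$ we show that a Schwartz function $f$ with spectrum in $|\xi_1|\le\lambda$, $\lambda\ge1$, satisfies
$$\|Lf\|_1\lesssim\lambda^{3/4}\big(\|f\|_1+\|L^2f\|_1\big).\tag{14}$$
On the dyadic piece $1+|\xi_1|\asymp\lambda$, the multiplier $(\xi_1+i)^{-1}$ has $\mathcal M_1$ norm $O(1/\lambda)$. So the theorem follows by summing (14) over dyadic $\lambda$.

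Normalize $\|f\|_1+\|L^2f\|_1=1$. Partition $\mathbb R$ into intervals $I$ of length $\lambda$, and put
$$\|g\|_{(q)}=\sum_I\lambda^{1-1/q}\|g\|_{L^q(I)}.$$
For functions on $\mathbb R^2$, take this norm in $z_1$ and integrate in $z_2$.

Let $V_s=e^{isD_1^2}\chi(D_1/\lambda)$. Its kernel is $O(|s|^{-1/2})$ everywhere. By integration by parts it is $O(\lambda^{-1}|z_1|^{-2})$ for $|z_1|\ge C\lambda(1+|s|)$. Hence
$$\|V_sg\|_{(\infty)}\lesssim\lambda(1+|s|)|s|^{-1/2}\|g\|_1.\tag{15}$$
If $g$ is supported in $[0,\lambda]$, Plancherel's theorem gives $\|V_sg\|_2\lesssim\|g\|_2$ and $\|z_1V_sg\|_2\lesssim\lambda(1+|s|)\|g\|_2$. By Cauchy–Schwarz and translation invariance, for all $g$,
$$\|V_sg\|_1\lesssim(1+|s|)^{1/2}\|g\|_{(2)}.\tag{16}$$

On functions with spectrum in $|\xi_1|\le\lambda$,
$$\hat k(L)g(\cdot,z_2)=\int k(s)V_sg(\cdot,z_2-s)\,ds.$$
Apply this to $f=(1+L^2)^{-1}(f+L^2f)$, where $k(s)=\frac12e^{-|s|}$. By (15), $\|f\|_{(\infty)}\lesssim\lambda$. Therefore
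$$\|f\|_{(2)}\le\|f\|_1^{1/2}\|f\|_{(\infty)}^{1/2}\lesssim\lambda^{1/2}.$$
Also $\|L^2f\|_{(2)}\lesssim\lambda$, since $L^2f=V_0L^2f$ and every translate of the kernel of $V_0$ has $(2)$-norm $O(\lambda)$.

Finally, for $\rho\ge1$ write
$$Lf=\frac{L}{\rho^2+L^2}\,(\rho^2f+L^2f).$$
The corresponding kernel has modulus $\frac12e^{-\rho|s|}$. By (16), $\|Lf\|_1\lesssim\rho\lambda^{1/2}+\lambda/\rho$. Taking $\rho=\lambda^{1/4}$ proves (14). ∎
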